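\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{assumption}[subsubsection]{Assumption}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Zb}{\breve{\Z}_p}
\newcommand{\Qb}{\breve{\Q}_p}
\newcommand{\OL}{\mathcal{O}}
\newcommand{\Ohat}{\widehat{\OL}_K^{\times}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gal}{\mathrm{gal}}
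\newcommand{\ps}[1]{\llbracket #1 \rrbracket}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\title{Vanishing Central Values of Hecke $L$-functions of CM Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a generic CM field has only finitely many self-dual Hecke characters of given conductor and root number~$+1$ with $L(1/2,\lambda)=0$. No condition is placed on the infinity type.
\end{abstract}

\maketitle

\section{Introduction}

Greenberg~\cite{Gr85} showed that an imaginary quadratic field has only finitely many self-dual Hecke characters of bounded conductor and root number~$+1$ whose $L$-function vanishes at the centre. Over a CM field~$K$ of degree~$2d \ge 4$, the infinity type has~$d$ free parameters in place of one, and to our knowledge the corresponding statement has not been proved for any such field.

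Let~$F$ be the maximal totally real subfield of~$K$, and let~$\varepsilon_{K/F}$ be the associated quadratic character. We call a unitary Hecke character~$\lambda$ of~$K$ \emph{critical} if
$$\lambda_{\infty}(x) = \prod_{\sigma \in \Sigma} \left( \sigma x/|\sigma x| \right)^{2 n_{\sigma}+1}$$
for a CM type~$\Sigma$ and a \emph{weight} $n = n(\lambda) \in \Z_{\ge 0}^{\Sigma}$. We call~$\lambda$ \emph{self-dual} if $\lambda|_{\A_F^{\times}} = \varepsilon_{K/F}$. A self-dual character is critical, and its root number~$W(\lambda)$ is~$\pm 1$. Here are two ways in which infinitely many central values of bounded conductor can vanish.
\begin{enumerate}
\item If~$\lambda$ is self-dual and~$W(\lambda)=-1$, then~$L(1/2,\lambda)=0$.
\item Let $K = \Q(\sqrt{-7},\sqrt{5})$, and let~$\lambda$ be the base change of a self-dual character of~$\Q(\sqrt{-7})$ of conductor~$(\sqrt{-7})$ and root number~$-1$. Then~$L(s,\lambda)$ is a product of two $L$-functions of sign~$-1$. So~$W(\lambda)=+1$, and yet~$L(1/2,\lambda)=0$.
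\end{enumerate}

In view of the second example, a hypothesis on~$K$ is needed. Write~$K^{\gal}$ and~$F^{\gal}$ for the Galois closures over~$\Q$. We say that~$K$ is \emph{generic} if $[K^{\gal}:F^{\gal}]$ has its largest possible value~$2^d$.

\begin{theorem} \label{theorem:main}
Let~$K$ be a generic CM field of degree~$2d \ge 4$, and let~$\mathfrak{f}$ be a non-zero ideal of~$\OL_K$. Among the self-dual Hecke characters~$\lambda$ of~$K$ with conductor dividing~$\mathfrak{f}$ and~$W(\lambda)=+1$, only finitely many satisfy~$L(1/2,\lambda)=0$.
\end{theorem}

For many fields, the proof also covers the characters which are not self-dual.

\begin{theorem} \label{theorem:all}
Suppose that~$d \ge 3$ is odd and $[K^{\gal}:\Q] = 2^d d!$. Apart from self-dual characters of root number~$-1$, only finitely many critical Hecke characters of~$K$ with conductor dividing~$\mathfrak{f}$ satisfy~$L(1/2,\lambda)=0$.
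\end{theorem}

A quartic CM field is generic exactly when it is not Galois over~$\Q$. In any degree, $K$ is generic as soon as some prime which splits completely in~$F$ has exactly one prime factor ramified in~$K/F$. In particular, $F$ is arbitrary in Theorem~\ref{theorem:main}. We obtain no bound for the exceptional weights, and the method says nothing about fields such as~$\Q(\zeta_5)$.

\subsection{Comparison with earlier results}
Hida~\cite{Hida} and Hsieh~\cite{Hsieh} proved that the anticyclotomic Katz $p$-adic $L$-function is non-zero when the sign allows it. This confines the weights with~$L(1/2,\lambda)=0$ to a $p$-adic analytic hypersurface. When~$d \ge 2$, such a hypersurface can contain infinitely many integer points. The finiteness theorems known to us concern families with one parameter. The work of Burungale and Hida~\cite{BH} applies when a single~$n_{\sigma}$ varies. Burungale, He, Tian and Ye~\cite{BHTY}, extending a theorem of Rohrlich~\cite{Rohrlich}, fix the weight and twist by characters of finite order ramified at one prime of degree one. The moment estimates of Masri and T.~Yang~\cite{MY} and of L.~Yang~\cite{Yang} produce non-vanishing values when the weight is small compared with the discriminant of~$K$. In the theorems above, $K$ is fixed and all the~$n_{\sigma}$ vary independently.

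\subsection{Primes with one inert place}
We work at a prime~$p$ which splits completely in~$F$ and has exactly one factor~$v$ inert in~$K$. Katz's measure~\cite{Katz78} is not available at such a prime. We show that the zeros are nevertheless detected by a bounded power series. Its variables are~$\exp(pn_{\sigma})-1$ at the split places and~$\exp(p\eta n_{\tau})-1$ at the inert place, where~$\eta \notin \Q_p$. The vanishing of a complex number does not depend on how it is viewed $p$-adically, so each~$\tau \in \Sigma$ in turn may be matched with~$v$. This gives~$d$ equations. They have finitely many common solutions, because~$\exp(pn)$ and~$\exp(p \eta n)$ are independent with respect to bounded functions.

For~$d=1$, this independence is a lemma of Calegari and Talebizadeh Sardari~\cite{CT}, who credit the phenomenon to Boxer. We prove a version in~$d$ variables by the method of Ax~\cite{Ax}. At the split places we use Serre--Tate expansions, as in~\cite{Hida}. At~$v$ we prove a cyclicity statement which resembles Rubin's conjecture on local units; the proof of that conjecture in~\cite{BKO} also uses quasi-canonical liftings. We further need a linear independence theorem modulo~$p$ of the kind introduced by Sinnott~\cite{Sinnott} and Hida~\cite{Hida} (see also~\cite{BH}), but at a non-ordinary point. The geometric input for it is proved in the appendix.

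\subsection{Some preliminaries on bounded power series}
Let~$p$ be an odd prime. Put~$k = \overline{\F}_p$, let~$\Zb$ be its ring of Witt vectors, and let~$\Omega$ be an algebraic closure of $\Qb = \Zb[1/p]$. The letter~$\OL$ denotes the ring of integers of a sufficiently large finite Galois extension of~$\Qb$, with uniformizer~$\varpi$. Fix a square root $\eta \in \Z_{p^2}$ of a non-square unit of~$\Z_p$, and write $\ee(x) = \exp(px)-1$.

\begin{lemma} \label{kummer}
Let~$B$ be a domain of characteristic zero which is a quotient of a power series ring over~$\Z_{p^2}$. Let $f,g \in 1+\mathfrak{m}_B$, and suppose that $\log g = \eta \log f$ at every $\overline{\Z}_p$-point of~$B$. Then~$f-1$ is nilpotent in~$B/p$.
\end{lemma}

\begin{proof}
Suppose not. Choose a prime~$\mathfrak{q}$ containing~$p$ but not~$f-1$ with $\dim B/\mathfrak{q}=1$, and then a prime $\mathfrak{p} \subset \mathfrak{q}$ not containing~$p$ with $\dim B/\mathfrak{p}=2$. Replacing~$B$ by~$B/\mathfrak{p}$, we may assume that~$B$ is a finite extension of~$\Z_{p^2}\ps{X}$. Let~$P(X,Z)$ be the minimal polynomial of~$f-1$ over this ring. Write $P \equiv Z^a P_1(X,Z) \bmod p$ with $P_1(X,0) \ne 0$. Since~$f-1$ is not nilpotent modulo~$p$, the series~$P_1$ is not a unit. Hence~$P_1(X,0)$ vanishes at~$X=0$, to some order~$b \ge 1$.

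Put $z_j = \exp(p)^{1/p^j}-1$, which has valuation~$p^{-j}$. For large~$j$, the series $z_j^{-a}P(X,z_j)$ is integral and reduces to~$P_1(X,0)$. By Weierstrass preparation it has a zero of degree at most~$b$ over~$\Q_{p^2}(z_j)$. Thus~$B$ has a point at which~$f = 1+z_j$ and the value~$g_j$ of~$g$ has bounded degree over~$\Q_{p^2}(z_j)$. By hypothesis, $g_j^{p^j} \in \exp(p\eta)\mu_{p^{\infty}}$. So the $p^j$th roots of~$\exp(p)$ and~$\exp(p\eta)$ generate an extension of~$\Q_{p^2}(\mu_{p^{\infty}})$ of degree~$O(p^j)$. But these two numbers form a $\Z_p$-basis of~$1+p\Z_{p^2}$, and $H^1(\Z_p^{\times},\mu_{p^j})=0$. By Kummer theory the degree is~$p^{2j}$, a contradiction.
\end{proof}

\begin{prop} \label{finite}
Let $S \subset \Z_p^d$. Suppose that for each~$i$ there is a series $\Phi_i \in \OL\ps{X_1,\ldots,X_d,Y}$ such that $\Phi_i(0,\ldots,0,Y) \not\equiv 0 \bmod \varpi$ and
$$\Phi_i(\ee(n_1),\ldots,\ee(n_d),\ee(\eta n_i)) = 0 \quad \text{for all } n \in S.$$
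Then~$S$ is finite.
\end{prop}

\begin{proof}
Any unit of~$\OL$ is sent to~$1$ by some $\Z_{p^2}$-linear map $\OL \to \Z_{p^2}$. Applying such a map to the coefficients, we may assume that~$\Phi_i$ has coefficients in~$\Z_{p^2}$.

Suppose that~$S$ is infinite. Let~$\mathcal{R}$ be the ring of functions on~$S$ induced by the Tate algebra $\Q_{p^2}\langle x_1,\ldots,x_d\rangle$. That algebra is Noetherian, so after passing to an infinite subset we may assume that~$\mathcal{R}$ is a domain. Let~$B \subset \mathcal{R}$ be the image of
$$\Z_{p^2}\ps{X_1,\ldots,X_d,Y_1,\ldots,Y_d}, \qquad X_i \mapsto \ee(x_i), \quad Y_i \mapsto \ee(\eta x_i).$$
The hypothesis shows that~$B$ is finite over~$\Z_{p^2}\ps{X_1,\ldots,X_d}$. Put $m = \dim B/p$.

Let~$\Omega^1_B$ and~$\Omega^1_{\mathcal{R}}$ be the modules of continuous differentials, tensored with the respective fraction fields. The first has dimension~$m$. An element of~$\mathrm{Frac}\,\mathcal{R}$ with zero differential is algebraic over~$\Q_{p^2}$, by Noether normalization. Evaluating it at a point of~$S$ shows that it lies in~$\Q_{p^2}$. Since some~$x_i$ is non-constant, the natural map $\rho: \Omega^1_B \to \Omega^1_{\mathcal{R}}$ is therefore non-zero. It kills the closed forms
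$$\vartheta_i = \dlog(1+Y_i) - \eta \dlog(1+X_i),$$
so their span $\Theta \subset \Omega^1_B$ has dimension at most~$m-1$.

Let $(\vartheta_i)_{i \in I}$ be a basis of~$\Theta$, and write $\vartheta_j = \sum_{i \in I} b_{ij}\vartheta_i$. Differentiating gives $\sum_{i \in I} db_{ij} \wedge \vartheta_i = 0$, whence $db_{ij} \in \Theta$. Thus $\rho(db_{ij})=0$ and $b_{ij} \in \Q_{p^2}$. It follows that
$$V = \Big\{ c \in \Q_{p^2}^d : \sum c_i \vartheta_i = 0 \Big\}$$
has dimension at least~$d-m+1$. Because $S \subset \Z_p^d$, conjugation of coefficients defines an automorphism of~$\mathcal{R}$. It fixes~$1+X_i$ and inverts~$1+Y_i$, so it preserves~$B$ and sends~$\vartheta_i$ to~$-\vartheta_i$. Hence~$V$ has a basis in~$\Z_p^d$.

For $c \in V \cap \Z_p^d$, put $f = \prod (1+X_i)^{c_i}$ and $g = \prod (1+Y_i)^{c_i}$. The function $\log g - \eta \log f$ is analytic on the rigid generic fibre of~$\mathrm{Spf}\,B$, which is irreducible~\cite[Thm.~2.3.1]{Conrad}. The points coming from~$S$ are dense in~$\mathrm{Spec}\,B$, so one of them is a smooth point. The function vanishes at that point and has zero differential near it. Hence it is identically zero. By Lemma~\ref{kummer}, the image of~$\mathrm{Spec}\,B/p$ in $\mathrm{Spec}\,\F_{p^2}\ps{X_1,\ldots,X_d}$ lies in the locus where $\prod(1+X_i)^{c_i}=1$ for all such~$c$. This locus has dimension at most~$m-1$. That is impossible, as~$B/p$ has dimension~$m$ and is finite over its image.
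\end{proof}

\subsection{Preliminaries on Eisenstein series} \label{eisenstein}
Fix a CM type~$\Sigma$. For $\alpha \in K^{\times}$ and $\nu \in \Z^{\Sigma}$, put $\alpha^{\Sigma} = \prod \sigma(\alpha)$ and $\alpha^{\nu} = \prod \sigma(\alpha)^{\nu_{\sigma}}$. For~$z$ in the unit polydisc of~$\C^{\Sigma}$, define
$$\xi_z: K \to \C^{\Sigma}, \qquad \xi_z(x) = (\sigma x - z_{\sigma} \overline{\sigma x})_{\sigma}.$$
The abelian varieties $A_z = \C^{\Sigma}/\xi_z(\OL_K)$ have real multiplication by~$\OL_F$, and this family uniformizes a connected Hilbert modular variety. The fibre $A = A_0$ has complex multiplication by~$\OL_K$. For a Schwartz function~$\phi$ on~$\A_{K,f}$, let~$E(\phi;z)$ be the value at~$s=0$ of the continuation of
\begin{equation} \label{series}
\frac{1}{[\OL_{F,+}^{\times}:U]} \sum_{x \in K^{\times}/U} \phi(x) \prod_{\sigma \in \Sigma} \xi_z(x)_{\sigma}^{-1} \, |\xi_z(x)_{\sigma}|^{-2s},
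\end{equation}
where~$U$ is any subgroup of finite index in the totally positive units which fixes~$\phi$. This is Hecke's Eisenstein series. Multiplied by the standard volume form on~$\C^{\Sigma}$, it is a holomorphic Hilbert modular form of parallel weight one, defined over~$\overline{\Q}$ if~$\phi$ has algebraic values (see~\cite[Ch.~III]{Katz78} and~\cite{Shimura}). The same formula attaches a differential of top degree to any complex abelian variety~$A'$ with real multiplication and any Schwartz function on~$H_1(A',\A_f)$. This rule is linear in the function and compatible with $F$-linear quasi-isogenies.

Write $E(\phi;z) = \sum c_{\nu}(\phi) z^{\nu}$, and put $(y\phi)(x) = \phi(xy)$ for $y \in \A_{K,f}^{\times}$. For $\alpha \in K^{\times}$ we have
\begin{equation} \label{rotate}
\xi_z(\alpha^{-1}x) = \alpha^{-1}\xi_{(\alpha/\overline{\alpha})z}(x), \qquad \text{hence} \qquad c_{\nu}(\alpha\phi) = \alpha^{\Sigma}(\alpha/\overline{\alpha})^{\nu} c_{\nu}(\phi).
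\end{equation}
Let~$\lambda$ be critical of type~$\Sigma$ and weight~$n$. Viewing~$\alpha$ as a finite id\`ele, we have $\lambda(\alpha)|\alpha|^{1/2} = \alpha^{-\Sigma}(\overline{\alpha}/\alpha)^n$. So $y \mapsto \lambda(y)|y|^{1/2}c_n(y\phi)$ is a function on a finite quotient of $\A_{K,f}^{\times}/K^{\times}$.

\begin{lemma} \label{tate}
The mean of this function is a non-zero multiple of~$Z(\phi,\lambda,1/2)$, where $Z(\phi,\lambda,s) = \int_{\A_{K,f}^{\times}} \phi(y)\lambda(y)|y|^s d^{\times}y$ is Tate's zeta integral.
\end{lemma}

\begin{proof}
Apply $\partial_z^n/n!$ to~(\ref{series}) at~$z=0$. The term indexed by~$x$ becomes $\phi(x)\lambda(x)|x|^{s+1/2}$ times $\prod_{\sigma} \binom{s+n_{\sigma}}{n_{\sigma}}$. Replace~$\phi$ by~$y\phi$, multiply by $\lambda(y)|y|^{s+1/2}$, and average over~$y$. The sum unfolds to a positive multiple of $Z(\phi,\lambda,s+1/2)$, and the binomial factor equals~$1$ at~$s=0$.
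\end{proof}

\section{The Argument}

\subsection{The kernel of~$T_p$ on the Lubin--Tate disc} \label{local}
Let~$\mathcal{G}$ be the Lubin--Tate formal group of~$\Q_{p^2}$ over~$\Zb$, with~$\Z_{p^2}$ acting on the Lie algebra through the inclusion $\Z_{p^2} \subset \Zb$. Its special fibre has a universal deformation over~$\Zb\ps{u}$, where we arrange that~$u=0$ corresponds to~$\mathcal{G}$. Let~$M$ be the module of invariant differentials of this deformation. It is free of rank one over~$\Zb\ps{u}$.

An element $\alpha \in \Z_{p^2}^{\times}$ acts on~$M$ by changing the marking~$\rho$ of a deformation: $(\alpha * f)(\mathcal{G}',\rho) = f(\mathcal{G}',\rho\alpha^{-1})$. The operator $f \mapsto \alpha^{-1}(\alpha * f)$ depends only on $\beta = \alpha/\overline{\alpha}$, and we denote it by~$[\beta]$. This is a continuous action of the group of units of norm one,
$$T = \mu_{p+1} \times \Gamma, \qquad \Gamma = \exp(p\eta\Z_p).$$
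Put $\Lambda = \Zb\ps{\Gamma} = \Zb\ps{Y}$, where $Y = [\exp(p\eta)]-1$. By the Kodaira--Spencer isomorphism, $[\beta]$ acts on $u^jM/u^{j+1}M$ by~$\beta^j$. Hence there is a non-zero functional $b_j: M/u^{j+1}M \to \Qb$, unique up to a scalar, with
\begin{equation} \label{bj}
b_j([\beta]f) = \beta^j b_j(f).
\end{equation}
The~$b_j$ separate the elements of~$M$.

Identify the Tate module of~$\mathcal{G}$ with~$\Z_{p^2}$. Each lattice $\Xi \subset \Q_{p^2}$ of volume~$1$ determines a deformation~$\mathcal{G}_{\Xi}$ and a quasi-isogeny $\mathcal{G} \to \mathcal{G}_{\Xi}$ which lifts the identity and carries~$\Xi$ onto the Tate module. For~$f \in M$, pull back~$f(\mathcal{G}_{\Xi})$ to~$\mathcal{G}$ and divide by a fixed generator of the differentials of~$\mathcal{G}$. Call the result $f(\Xi) \in \Omega$. Let $\chi: \Gal(\Omega/\Qb) \to \Z_{p^2}^{\times}$ be the Lubin--Tate character, which is surjective. By construction,
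\begin{equation} \label{galois}
([\alpha/\overline{\alpha}]f)(\Xi) = f(\alpha\Xi), \qquad \gamma(f(\Xi)) = f(\chi(\gamma)\Xi).
\end{equation}

\begin{df}
Let~$\NN$ be the set of~$f \in M$ such that $\sum_{\Xi \supset \Xi'} f(\Xi) = 0$ for each lattice~$\Xi'$ of volume~$1/p$. The sum is over the~$p+1$ lattices of volume~$1$ containing~$\Xi'$.
\end{df}

The submodule~$\NN$ is closed, saturated and $T$-stable. By Galois descent, the same conditions cut out $\NN_{\OL} = \NN \otimes \OL$ inside $M_{\OL} = M \otimes \OL$.

\begin{lemma} \label{cyclic}
For each character~$\delta$ of~$\mu_{p+1}$, the eigenspace~$\NN^{\delta}$ is a cyclic $\Lambda$-module.
\end{lemma}

\begin{proof}
For~$f \in M$, let~$\ord f$ be the order of vanishing of $f \bmod p$ at~$u=0$. Multiplication by the maximal ideal of~$\Lambda$ strictly increases any finite order. For~$r \ge 2$, put $m_r = (p+1)(p^{2r-1}-1)$. We claim that for any $f,g \in \NN^{\delta}$ there is an $a \in \Lambda$ such that one of $f-ag$ and $g-af$ has order at least~$m_r$.

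Let~$H_s$ be the fixed field of $\chi^{-1}((\Z_p+p^s\Z_{p^2})^{\times})$. It is totally ramified over~$\Qb$ with group~$T/\Gamma^{p^{s-1}}$, and its uniformizers have valuation $\epsilon_s = 1/((p+1)p^{s-1})$. Put $\Xi_r = p^{-r}\Z_p + p^r\Z_{p^2}$. Then~$\mathcal{G}_{\Xi_r}$ is a quasi-canonical lifting of level~$2r$, and its parameter~$u_r$ is a uniformizer of~$H_{2r}$ by~\cite[Prop.~5.3]{Gross}. By~(\ref{galois}), the map $f \mapsto f(\Xi_r)$ from~$M$ to~$H_{2r}$ is $T$-equivariant.

By the normal basis theorem, the $\delta$-part of the additive quotient $H_{2r}/H_{2r-1}$ is a line over a cyclotomic extension of~$\Qb$. The ring~$\Lambda$ acts on this line through a surjection onto the valuation ring of that extension. Of any two vectors in the line, one is therefore a $\Lambda$-multiple of the other. So we can choose $h = f-ag$ or $h=g-af$ with $h(\Xi_r) \in H_{2r-1}$.

The lattices of volume~$1$ containing $p^{1-r}\Z_p+p^r\Z_{p^2}$ are~$\Xi_{r-1}$ and the~$p$ conjugates of~$\Xi_r$ over~$H_{2r-1}$. Since~$h \in \NN$, we obtain
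\begin{equation} \label{trace}
p\,h(\Xi_r) = -h(\Xi_{r-1}).
\end{equation}
The quasi-isogeny $\mathcal{G} \to \mathcal{G}_{\Xi_r}$ is~$p^{-r}$ times an isogeny with cyclic kernel of order~$p^{2r}$. This kernel has $p^s-p^{s-1}$ points of order~$p^s$, each of valuation $1/(p^{2s}-p^{2s-2})$. So the derivative of the isogeny has valuation $\epsilon_1+\cdots+\epsilon_{2r}$. Regarding~$h$ as a power series by choosing a basis of~$M$, we get
$$v_p(h(\Xi_r)) = v_p(h(u_r)) - r + \epsilon_1 + \cdots + \epsilon_{2r}.$$
Thus~(\ref{trace}) gives $v_p(h(u_{r-1})) = v_p(h(u_r)) + (p+1)\epsilon_{2r}$.

Suppose that $m = \ord h < m_r$, that is, $(m+p+1)\epsilon_{2r} < 1$. Then $v_p(h(u_r)) = m\epsilon_{2r}$ and $v_p(h(u_{r-1})) < 1$. The latter forces $v_p(h(u_{r-1})) = mp^2\epsilon_{2r}$. Hence $mp^2 = m+p+1$, or $m(p-1)=1$. This is impossible for odd~$p$, and the claim follows.

We may assume that $\NN^{\delta} \ne 0$. Choose $g \in \NN^{\delta}$ of least order, which is finite by saturation. Let $f \in \NN^{\delta}$. If $\ord(g-af) > \ord g$, then~$a$ is a unit, by the choice of~$g$. So the claim shows that $f \bmod p$ is a $u$-adic limit of elements of~$k\ps{Y}g$. That submodule is closed, because~$Y$ increases orders. Therefore $\NN^{\delta} = \Lambda g + p\NN^{\delta}$, and iterating gives $\NN^{\delta} = \Lambda g$.
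\end{proof}

\subsection{Some reductions} \label{reductions}
From now on~$K$ is generic and~$d \ge 2$. A CM subfield of degree~$2d_0$ would give $[K^{\gal}:F^{\gal}] \le 2^{d_0}$. So~$K$ has no proper CM subfield, and its only roots of unity are~$\pm 1$.

Let $\varepsilon = \lambda|_{\A_F^{\times}}$ for a critical~$\lambda$. This is a totally odd character of finite order. Call a prime~$p$ \emph{suitable} for~$\varepsilon$ if it splits completely in~$F$, one place~$v|p$ is inert in~$K$, the others are split, and~$\varepsilon$ is unramified at~$v$ with $\varepsilon(v)=-1$.

\begin{lemma} \label{primes}
For any~$\lambda$ considered in Theorem~\ref{theorem:main} or~\ref{theorem:all}, infinitely many primes are suitable for~$\varepsilon$.
\end{lemma}

\begin{proof}
Let $s \in \Gal(K^{\gal}/F^{\gal}) = \{\pm 1\}^d$ change the sign belonging to~$K$ and no other. By Chebotarev's theorem, applied to primes of~$F$ of degree one, it suffices to lift~$s$ to an element of $\Gal(\overline{\Q}/F)$ on which $\varepsilon=-1$. If $\varepsilon = \varepsilon_{K/F}$, any lift will do. In the setting of Theorem~\ref{theorem:all}, we have $\Gal(K^{\gal}/F) = \langle s \rangle \times (\{\pm 1\}^{d-1} \rtimes S_{d-1})$. Complex conjugation differs from~$s$ by a product of~$d-1$ conjugate involutions, which lies in the commutator subgroup since~$d$ is odd. So~$s$ lifts to the product of a complex conjugation and some commutators.
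\end{proof}

Let $J = \{ y \in \A_{K,f}^{\times} : y/\overline{y} \in \Ohat \}$. This group contains~$\A_{F,f}^{\times}$, and it contains $F^{\times}\Ohat$ with finite index. Critical characters of conductor dividing~$\mathfrak{f}$ thus have only finitely many restrictions to~$J$, all of finite order. Only finitely many such characters have any given infinity type. To prove both theorems, it is enough to derive a contradiction from the following.

\begin{assumption} \label{assum}
Let~$\mathfrak{X}$ be the set of critical characters with a given CM type~$\Sigma$ and a given restriction~$\psi$ to~$J$. There is an infinite subset $S \subset \mathfrak{X}$ such that:
\begin{enumerate}
\item $L(1/2,\lambda)=0$ for every~$\lambda \in S$.
\item No element of~$S$ is self-dual with root number~$-1$.
\item Infinitely many primes are suitable for the common restriction~$\varepsilon$ of these characters to~$\A_F^{\times}$.
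\end{enumerate}
\end{assumption}

We are free to replace~$S$ by an infinite subset. The next lemma is our only use of ordinary primes.

\begin{lemma} \label{katz}
After shrinking~$S$, the following holds for each $\tau \in \Sigma$. The set
$$\{ n_{\tau}(\lambda) : \lambda \in \mathfrak{X}, \ L(1/2,\lambda) \ne 0\}$$
is non-empty, and it contains all but finitely many of the integers $n_{\tau}(\lambda)$ with $\lambda \in S$.
\end{lemma}

\begin{proof}
Take a large prime~$q$ which splits completely in~$K$. The Galois group~$\Gamma^-$ of the anticyclotomic $\Z_q^d$-extension of~$K$ is $(1+q\Z_q)^{\Sigma}$. The ratio of two elements of~$\mathfrak{X}$ is unramified and trivial on~$\A_F^{\times}$, so its $q$-adic avatar is a character of a fixed extension of~$\Gamma^-$ by a finite group. After shrinking~$S$, we may therefore find $\lambda_1 \in S$ such that~$S$ lies in the set~$\mathfrak{X}_1$ of $\lambda \in \mathfrak{X}$ for which $\lambda/\lambda_1$ factors through~$\Gamma^-$.

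Let~$h$ be the class number of~$K$. Sending~$y$ to $\sigma(\overline{\alpha}/\alpha)^2$, where $y^h \in \alpha\Ohat$, defines a Hecke character trivial on~$J$. Multiplication by it raises~$n_{\sigma}$ by~$2h$. Hence the set of weights of~$\mathfrak{X}_1$ is stable under adding $H\Z_{\ge 0}^{\Sigma}$ for some~$H \ge 1$.

The measure of Katz and Hida--Tilouine~\cite{Katz78,HT} gives a power series~$\mathcal{L}$ in~$d$ variables over a $q$-adic discrete valuation ring such that, for $\lambda \in \mathfrak{X}_1$ of weight~$n$,
$$L(1/2,\lambda) = 0 \iff \mathcal{L}\big( ((1+q)^{n_{\sigma}}-1)_{\sigma} \big) = 0.$$
(The modified Euler factors are non-zero because~$\lambda$ is unitary.) By~\cite[Thms.~A and~B]{Hsieh}, the measure on~$\Gamma^-$ with a branch character of weight~$0$ is non-zero in each of two cases: the character is self-dual of root number~$+1$; or it is not self-dual modulo~$q$, and is non-trivial modulo~$q$ at every non-split prime dividing its conductor.

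To apply this, twist~$\lambda_1$ to weight~$0$ by a Hecke character factoring through~$\Gamma^-$, possibly ramified at~$q$. This does not alter~$\varepsilon$ or the components at non-split finite places. In the self-dual case it preserves the root number, since the local signs at~$\sigma$ and at the corresponding place above~$q$ are both multiplied by~$(-1)^{n_{\sigma}(\lambda_1)}$. As~$q$ is large, one of the two cases holds, so $\mathcal{L} \ne 0$.

A non-zero bounded power series cannot vanish on a product of infinite sets. This gives the first assertion. It also gives the second, because~$\mathcal{L}$ becomes identically zero for only finitely many values of the variable indexed by~$\tau$.
\end{proof}

We next choose a Schwartz function. Let $\phi^0 = \otimes \phi^0_{\mathfrak{q}}$, where~$\phi^0_{\mathfrak{q}}$ is the characteristic function of~$\OL_{K,\mathfrak{q}}$ if~$\psi$ is trivial on~$\OL_{K,\mathfrak{q}}^{\times}$, and otherwise is~$\psi^{-1}$ on~$\OL_{K,\mathfrak{q}}^{\times}$ and zero elsewhere. Put
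$$\phi = \sum_{j \in J/F^{\times}\Ohat} \psi(j)|j|^{1/2} \, j\phi^0.$$
Let~$\CC$ be a set of representatives for $\A_{K,f}^{\times}/K^{\times}J$. We choose the representatives~$j$ and~$y \in \CC$ to have almost all components equal to~$1$. By~(\ref{rotate}), the form $\psi(j)|j|^{1/2}E(jy\phi^0)$ depends only on the class of~$j$. Hence
\begin{equation} \label{eigen}
E(jy\phi) = \psi(j)^{-1}|j|^{-1/2}E(y\phi) \qquad (j \in J).
\end{equation}
For $\lambda \in \mathfrak{X}$ of weight~$n$, we have $Z(\phi^0,\lambda,s) = L(s,\lambda)$. So Lemma~\ref{tate} gives
\begin{equation} \label{period}
\sum_{y \in \CC} \lambda(y)|y|^{1/2}c_n(y\phi) = (\text{non-zero constant}) \cdot L(1/2,\lambda).
\end{equation}
By Lemma~\ref{katz}, $E(y_0\phi) \ne 0$ for some $y_0 \in \CC$. Fix a cusp and a non-zero Fourier coefficient~$a(\mu)$ of this form, with $\mu \in F^{\times}$.

Let~$\MM$ be the geometrically connected Hilbert modular scheme containing the~$A_z$, with full level~$N \ge 3$ chosen so that all the~$E(y\phi)$ for~$y \in \CC$ are defined on it~\cite{Rapoport}. Fix a suitable prime~$p$ so large that:
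\begin{enumerate}
\item $p$ is prime to~$2N\mathfrak{f}$, to the class number~$h$, and to the polarization module;
\item the chosen id\`eles~$j$ and~$y$ have component~$1$ at~$p$;
\item at every place of~$\overline{\Q}$ above~$p$, the forms~$E(y\phi)$ are integral, and~$\mu$ and~$a(\mu)$ are units.
\end{enumerate}
The proof of~(\ref{eigen}) still applies if the component of~$\phi$ at~$p$ is replaced by any function invariant under $(\OL_K \otimes \Z_p)^{\times}$. For $j \in \A_{F,f}^{\times}$, invariance under $(\OL_F \otimes \Z_p)^{\times}$ is enough. Finally, we shrink~$S$ so that~$n(\lambda)$ is constant modulo~$p^2-1$.

\subsection{Expansions at the CM point} \label{expansions}
Fix $\tau \in \Sigma$, and choose an isomorphism $\C \simeq \Omega$ under which~$\tau$ induces the inert place~$v$. We use~$\tau$ to identify~$K_v$ with~$\Q_{p^2}$. The elements of $\Sigma' = \Sigma \smallsetminus \{\tau\}$ correspond to the other places of~$F$ above~$p$. For $\nu \in \Z^{\Sigma}$, write~$\nu'$ for its restriction to~$\Sigma'$.

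Let~$\XX = \MM_k$, and let~$x \in \XX(k)$ be the reduction of~$A$. The $p$-divisible group of~$A$ is the product of~$\mathcal{G}$ and of one copy of $\mu_{p^{\infty}} \times \Q_p/\Z_p$ for each $\sigma \in \Sigma'$. By Serre--Tate theory~\cite{Katz81}, the completed local ring of~$\MM$ at~$x$ is
$$R = \Zb\ps{u}\ps{t_{\sigma}-1 : \sigma \in \Sigma'},$$
and~$A$ is the point $u=0$, $t=1$. For $\sigma \in \Sigma'$, the Hodge line bundle~$\omega_{\sigma}$ is trivialized over~$R$ by the standard differential~$e_{\sigma}$ of~$\widehat{\G}_m$. The form~$E(y\phi)$ thus has an expansion $G_y \in M_{\OL}\ps{t-1}$. For any~$G$ in this module and $a \in \Z_{\ge 0}^{\Sigma'}$, put
$$D^aG = \prod_{\sigma \in \Sigma'} \left( t_{\sigma}\frac{\partial}{\partial t_{\sigma}} \right)^{a_{\sigma}} G \, \Big|_{t=1} \in M_{\OL}.$$

The group $(\OL_K \otimes \Z_p)^{\times}$ acts on~$M_{\OL}\ps{t-1}$ by changing markings. As before, we put $[\beta]G = \alpha^{-\Sigma}(\alpha * G)$ for $\beta = \alpha/\overline{\alpha}$. The completion of $R \otimes \Omega$ at the point~$A$ is the ring~$\C\ps{z}$ of~\S\ref{eisenstein}. So every~$G$ has Taylor coefficients~$c_{\nu}(G)$, and $c_{\nu}(G_y) = c_{\nu}(y\phi)$.

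\begin{lemma} \label{taylor}
We have $c_{\nu}([\beta]G) = \beta^{\nu}c_{\nu}(G)$ and $D^a[\beta]G = \beta^a[\beta_v]D^aG$. The functional~$c_{\nu}$ is a non-zero multiple of $b_{\nu_{\tau}} \circ D^{\nu'}$.
\end{lemma}

\begin{proof}
Let $\alpha \in K^{\times}$ be a unit at~$p$. Its action relates each deformation to another one by a prime-to-$p$ quasi-isogeny, which specializes to~$\alpha$ on~$A$. On~$\C\ps{z}$ this correspondence is given by~(\ref{rotate}), so $(\alpha * G)(z) = \alpha^{\Sigma}G((\alpha/\overline{\alpha})z)$. Such~$\alpha$ are dense, and the first formula follows.

The factor of the group at the place of $\sigma \in \Sigma'$ acts by raising~$t_{\sigma}$ to a power and multiplying~$e_{\sigma}$ by a scalar. Comparing eigenvalues at the point~$A$, we see that the power is~$\sigma(\alpha/\overline{\alpha})$ and the scalar is~$\sigma(\alpha)$. This gives the second formula. Finally, the characters~$\beta^{\nu}$ are distinct. So up to a scalar, $c_{\nu}$ is the only functional with eigenvalue~$\beta^{\nu}$ which depends on a finite jet at~$A$. By~(\ref{bj}), $b_{\nu_{\tau}} \circ D^{\nu'}$ is a non-zero functional of this kind.
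\end{proof}

\begin{lemma} \label{hecke}
The series~$G_y$ lies in~$\NN_{\OL}\ps{t-1}$.
\end{lemma}

\begin{proof}
It suffices to check the relations after giving~$t$ an arbitrary value in the open polydisc. The fibre at~$(0,t)$ is a complex point of~$\MM$, hence is some~$A_z$. The fibres at the points~$(\mathcal{G}_{\Xi},t)$ are obtained from it by changing only the lattice at~$v$. So the sum over $\Xi \supset \Xi'$ is a multiple of the value at~$z$ of the Eisenstein series in which the $v$-component of~$y\phi$ is replaced by
$$\sum_{\Xi \supset \Xi'} \one_{\Xi} = \one_{p^{-1}\Xi'} + p\one_{\Xi'}.$$
Apply~(\ref{eigen}), with~$\one_{\Xi'}$ at~$v$, to the id\`ele~$j$ equal to~$p$ at~$v$ and to~$1$ elsewhere. Since $\psi(j)^{-1}|j|^{-1/2} = \varepsilon(v)^{-1}p = -p$, the two terms cancel.
\end{proof}

In the usual way, $G_y$ is the transform $\int t^w$ of an $\NN_{\OL}$-valued measure in the variable $w \in \Z_p^{\Sigma'}$, whose moments are the~$D^aG_y$. Let~$G_y^{\flat}$ correspond to the restriction of this measure to~$(\Z_p^{\times})^{\Sigma'}$.

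\begin{lemma} \label{deplete}
If $\lambda \in S$ has weight~$n$, then $\sum_{y \in \CC} \lambda(y)|y|^{1/2}c_n(G_y^{\flat}) = 0$.
\end{lemma}

\begin{proof}
The series~$G_y^{\flat}$ is obtained by applying $G(t_{\sigma}) \mapsto G(t_{\sigma}) - p^{-1}\sum_{\zeta^p=1}G(\zeta t_{\sigma})$ in each variable. For $\zeta \in \mu_p^{\Sigma'}$, the deformations with parameters~$(u,t)$ and~$(u,\zeta t)$ have the same quotient by their canonical subgroups at the split places. So they are related by a quasi-isogeny which lifts the identity and preserves the~$e_{\sigma}$. It follows that~$G_y(u,\zeta t)$ has the Taylor series of the Eisenstein series in which the $p$-component of~$y\phi$ is replaced by the characteristic function of a lattice $\Xi_{\zeta} \subset K \otimes \Q_p$.

The group $(\OL_K \otimes \Z_p)^{\times}$ permutes the~$\Xi_{\zeta}$ as it permutes the points~$(0,\zeta)$. Hence $c_n(G_y^{\flat}) = c_n(y\phi^{\flat})$, where~$\phi^{\flat}$ agrees with~$\phi$ away from~$p$ and is invariant under this group. By~(\ref{eigen}) and Lemma~\ref{tate}, our sum is a multiple of $Z(\phi^{\flat},\lambda,1/2)$. This vanishes, because $Z(\phi^{\flat},\lambda,s)/L(s,\lambda)$ is entire.
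\end{proof}

\subsection{Linear independence modulo~$p$}
Let $K^1 \subset T$ be the group of elements of~$K$ of norm one to~$F$.

\begin{lemma} \label{independent}
Let $\beta_1,\ldots,\beta_r \in T$ be distinct modulo~$K^1$. Let $y_1,\ldots,y_r \in \CC$, with at least one equal to~$y_0$, and let $\kappa_1,\ldots,\kappa_r \in \OL^{\times}$. Then for every $a \in \Z_{\ge 0}^{\Sigma'}$,
$$\sum_i \kappa_i [\beta_i] D^aG_{y_i} \not\equiv 0 \mod \varpi.$$
\end{lemma}

\begin{proof}
We recall the partial theta operators (\cite[\S2.6]{Katz78}, \cite{AG}). For $\sigma \in \Sigma$, let $h_{\sigma} \in H^0(\XX,\omega_{\sigma}^{p-1})$ be the partial Hasse invariant. Adjoin to~$k(\XX)$ a $(p-1)$st root~$s_{\sigma}$ of each~$h_{\sigma}$. Under the Kodaira--Spencer isomorphism $\bigoplus \omega_{\sigma}^2 \simeq \Omega^1_{\XX}$, the~$s_{\sigma}^2$ give a basis of differentials. Let~$\theta_{\sigma}$ be the dual basis of derivations. Up to a non-zero constant, $\theta_{\sigma}$ multiplies the Fourier coefficient of index~$\mu$ by~$\sigma(\mu)$. Put
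$$Q_y = \Big( \prod_{\sigma \in \Sigma'} \theta_{\sigma}^{a_{\sigma}} \Big( E(y\phi) \Big/ \prod_{\sigma \in \Sigma} s_{\sigma} \Big) \Big)^{p-1}.$$
This does not depend on the choice of roots, so it lies in~$k(\XX)$. Our choice of~$p$ ensures that $Q_{y_0} \ne 0$.

Now expand at~$x$. For $\sigma \in \Sigma'$ we may take $s_{\sigma} = e_{\sigma}$, and~$e_{\sigma}^2$ corresponds to a constant multiple of $\dlog t_{\sigma}$ by~\cite{Katz81}. The section~$h_{\tau}$ comes from the $u$-disc, where it has a simple zero, and~$\omega_{\tau}^2$ corresponds to the line spanned by~$du$. So for $\sigma \in \Sigma'$, the derivation~$\theta_{\sigma}$ is a constant multiple of $t_{\sigma}\partial/\partial t_{\sigma}$.

For $\beta = \alpha/\overline{\alpha} \in T$, let $\gamma_{\beta}: \mathrm{Spec}\,k\ps{u} \to \XX$ be the map given on functions by setting~$t=1$ and then applying~$\alpha$. By Theorem~\ref{theorem:dense} of the appendix, the maps~$\gamma_{\beta_i}^*$ embed~$k(\XX)$ as~$r$ algebraically independent subfields of~$k(\!(u)\!)$. By the previous paragraph, the element
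$$f_i = ([\beta_i]D^aG_{y_i} \bmod \varpi)/s_{\tau} \in k(\!(u^{1/(p-1)})\!)$$
has $(p-1)$st power equal to a non-zero constant times~$\gamma_{\beta_i}^*Q_{y_i}$. It is therefore algebraic over the $i$th subfield. If $\sum \kappa_i f_i = 0$, then~$f_i$ is also algebraic over the compositum of the others, so $f_i \in k$. But a non-zero~$f_i$ has $u$-adic valuation in $\Z - 1/(p-1)$. Hence every~$f_i$ is zero, which contradicts $Q_{y_0} \ne 0$.
\end{proof}

\subsection{The set~$S$ is finite}

\begin{prop} \label{equation}
Let $\tau \in \Sigma$. After shrinking~$S$, there is a power series $\Phi_{\tau}(X,Y)$ over~$\OL$, in variables $X = (X_{\sigma})_{\sigma \ne \tau}$ and~$Y$, such that $\Phi_{\tau}(0,Y) \not\equiv 0 \bmod \varpi$ and
$$\Phi_{\tau}\big( (\ee(n_{\sigma}))_{\sigma \ne \tau}, \ee(\eta n_{\tau}) \big) = 0$$
for the weight~$n$ of every $\lambda \in S$.
\end{prop}

\begin{proof}
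If~$n_{\tau}$ takes some value~$m$ infinitely often on~$S$, we may take $\Phi_{\tau} = Y - \ee(\eta m)$. So suppose that it takes each value finitely often, and use the notation of~\S\ref{expansions}. The character $\delta(\zeta) = \zeta^{n_{\tau}}$ of~$\mu_{p+1}$ is the same for all $\lambda \in S$. Let~$\mathrm{pr}_{\delta}$ be the associated projector, and let~$g$ be a generator of~$\NN^{\delta}$, as in Lemma~\ref{cyclic}.

By~(\ref{period}) and Lemmas~\ref{taylor} and~\ref{hecke}, the functional~$b_m$ is non-zero on~$\NN$ whenever $m = n_{\tau}(\lambda')$ for some $\lambda' \in \mathfrak{X}$ with $L(1/2,\lambda') \ne 0$. By Lemma~\ref{katz} and~(\ref{bj}), we may thus discard finitely many elements of~$S$ and assume that
\begin{equation} \label{nonzero}
b_{n_{\tau}}(g) \ne 0 \quad \text{for all } \lambda \in S.
\end{equation}

We first remove the dependence on~$\lambda$ from the coefficients in Lemma~\ref{deplete}. For $y \in \CC$, write $y^h \in \alpha_y\Ohat$ with $\alpha_y \in K^{\times}$. Let $\beta_y \in 1+p(\OL_K \otimes \Z_p)$ be the unique element with
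$$\beta_y^{h(p^2-1)} = (\alpha_y/\overline{\alpha}_y)^{p^2-1}.$$
It has norm one. Put $\kappa_y = \lambda(y)|y|^{1/2}\beta_y^n$. Then $\kappa_y^{h(p^2-1)}$ is a $p$-adic unit independent of $\lambda \in \mathfrak{X}$. Shrinking~$S$, we may assume that the~$\kappa_y$ themselves are independent of $\lambda \in S$. Define
$$G = \sum_{y \in \CC} \kappa_y [\beta_y^{-1}] G_y^{\flat}.$$
By Lemmas~\ref{taylor} and~\ref{deplete}, the weight~$n$ of any $\lambda \in S$ satisfies $c_n(G)=0$, that is,
\begin{equation} \label{vanish}
b_{n_{\tau}}(\mathrm{pr}_{\delta}D^{n'}G) = 0.
\end{equation}

The series $\mathrm{pr}_{\delta}G$ corresponds to an $\NN_{\OL}^{\delta}$-valued measure supported on the units. A unit~$w \in \Z_p^{\times}$ with Teichm\"uller representative~$\widetilde{w}$ satisfies $w^m = \widetilde{w}^m (1+\ee(m))^{\log(w)/p}$. Since~$n'$ is constant modulo~$p-1$ on~$S$, there are elements $f_I \in \NN_{\OL}^{\delta}$ such that
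$$\mathrm{pr}_{\delta}D^{n'}G = \sum_I f_I X^I \quad \text{at } X_{\sigma} = \ee(n_{\sigma}).$$
Write $f_I = a_I(Y)g$ with $a_I \in \OL\ps{Y}$, and set $\Phi_{\tau} = \sum_I a_I(Y)X^I$. By~(\ref{bj}), the left side of~(\ref{vanish}) equals
$$\Phi_{\tau}\big( (\ee(n_{\sigma}))_{\sigma \ne \tau}, \ee(\eta n_{\tau}) \big) \cdot b_{n_{\tau}}(g).$$
With~(\ref{nonzero}), this gives the required vanishing.

It remains to prove that $f_0 \not\equiv 0 \bmod \varpi$. Fix one $\lambda \in S$, and put $a_{\sigma} = n_{\sigma}+p-1$ for $\sigma \in \Sigma'$. Then $D^{n'}G_y^{\flat} \equiv D^aG_y \bmod p$, so
\begin{equation} \label{constant}
f_0 \equiv \frac{1}{p+1} \sum_{y \in \CC} \sum_{\zeta \in \mu_{p+1}} \kappa_y \delta(\zeta)^{-1} [\zeta\beta_{y,v}^{-1}] D^aG_y \mod \varpi.
\end{equation}
An element $\alpha \in K^{\times}$ with $\overline{\alpha} = -\alpha$ lies in~$J$. Comparing~(\ref{rotate}) with~(\ref{eigen}) for this element shows that $c_{\nu}(G_y)=0$ unless $\sum \nu_{\sigma} \equiv \sum n_{\sigma} \bmod 2$. By Lemma~\ref{taylor}, it follows that $[-1]D^aG_y = \delta(-1)D^aG_y$. So the terms of~(\ref{constant}) indexed by~$\zeta$ and~$-\zeta$ are equal.

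Suppose that $\zeta\beta_{y,v}^{-1} = (\alpha/\overline{\alpha}) \, \zeta'\beta_{y',v}^{-1}$ with $\alpha \in K^{\times}$. Raising to the power $h(p^2-1)$ gives an identity in~$K$, and taking ideals shows that $y'/(\alpha y) \in J$. Hence~$y=y'$. Then $\zeta/\zeta'$ is a root of unity in~$K$, so $\zeta' = \pm\zeta$. Thus the elements $\zeta\beta_{y,v}^{-1}$, for $y \in \CC$ and $\zeta \in \mu_{p+1}/\{\pm 1\}$, are distinct modulo~$K^1$. By Lemma~\ref{independent}, the sum~(\ref{constant}) is non-zero.
\end{proof}

Apply Proposition~\ref{equation} to each $\tau \in \Sigma$ in succession. The isomorphism $\C \simeq \Omega$ changes with~$\tau$, but the prime~$p$ does not, and the conclusions involve only the integers~$n_{\sigma}$. We are left with an infinite set~$S$ whose weights satisfy the hypotheses of Proposition~\ref{finite}. So only finitely many weights occur, and each occurs finitely often. This contradicts Assumption~\ref{assum}, and proves Theorems~\ref{theorem:main} and~\ref{theorem:all}. \qed

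\appendix

\section{Zariski density of twisted Lubin--Tate discs}

We keep the notation $\XX$, $x$, $T$, $K^1$ and~$\gamma_{\beta}$ introduced above.

\begin{theorem} \label{theorem:dense}
If $\beta_1,\ldots,\beta_r \in T$ are distinct modulo~$K^1$, then the map
$$(\gamma_{\beta_1},\ldots,\gamma_{\beta_r}): \mathrm{Spec}\,k\ps{u} \to \XX^r$$
has Zariski dense image.
\end{theorem}

The proof plays monodromy against a Hecke symmetry, in the manner of Edixhoven~\cite{Edixhoven}, and ends with Chai's argument at supersingular points~\cite{Chai}. Let~$\YY$ be the closure of the image. It is irreducible and generically ordinary. Let $A_1,\ldots,A_r$ be the abelian varieties over $k(\YY) \subset k(\!(u)\!)$ given by the~$r$ projections. Fix a large prime $\ell \ne p$ which splits completely in~$K$, and put $F_{\ell} = F \otimes \Q_{\ell}$ and $\OL_{\ell} = \OL_F \otimes \Z_{\ell}$.

\begin{lemma} \label{monodromy}
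The absolute Galois group of~$k(\YY)$ acts on the $\ell$-adic Tate modules of the~$A_i$ through an open subgroup of~$\SL_2(\OL_{\ell})^r$.
\end{lemma}

\begin{proof}
The reduction~$A_k$ is not supersingular, since~$d \ge 2$. So every power of its Frobenius generates a CM subfield of~$K$, which must be~$K$. By Tate's theorem, $\End^0(A_k) = K$.

Consider the universal deformation of~$\mathcal{G}_k$ over the integers of a finite extension of~$k(\!(u)\!)$. Its algebra of quasi-endomorphisms is~$\Q_p$. Indeed, this algebra embeds in a division algebra by specialization, and in $\Q_p \times \Q_p$ because the generic fibre is ordinary.

Write $\beta_i = \alpha_i/\overline{\alpha}_i$. A non-zero geometric homomorphism $A_i \to A_j$ extends over such a ring, and specializes to some $\alpha \in K^{\times}$. Looking at the factor at~$v$, we find that $\alpha(\alpha_i/\alpha_j)^{\pm 1} \in \Q_p$. Hence $\beta_i/\beta_j \in K^1$, so~$i=j$ and $\alpha \in F$. The geometric endomorphism algebra of~$\prod A_i$ is therefore~$F^r$.

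Descend~$\YY$ to a finite field. By Zarhin's theorem~\cite{Zarhin} (semisimplicity and the Tate conjecture for endomorphisms, over finitely generated fields of odd characteristic), the~$rd$ two-dimensional summands of the rational Tate modules are absolutely irreducible and pairwise non-isomorphic on every open subgroup of the arithmetic Galois group. They all have the same determinant. By Goursat's lemma, the Lie algebra of the image surjects onto each pair of factors of~$\mathfrak{pgl}_2^{rd}$, and hence onto the whole product (compare~\cite{Ribet}). Its derived algebra is thus~$\mathfrak{sl}_2^{rd}$. The geometric Galois group contains all commutators, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:dense}]
Let $\XX_{\infty} \to \XX$ be the tower of symplectic $\ell$-power level structures. It is a pro-\'etale $\SL_2(\OL_{\ell})$-torsor on which~$\SL_2(F_{\ell})$ acts. Lift~$x$ to a point~$x_{\infty}$, and lift each~$\gamma_{\beta_i}$ through it. Let $\xi \in \XX_{\infty}^r$ be the image of the generic point of~$\mathrm{Spec}\,k\ps{u}$. The stabilizer of~$\xi$ in~$\SL_2(F_{\ell})^r$ contains its decomposition group, which is open by Lemma~\ref{monodromy}.

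Choose $\alpha \in K^1$ which is a unit away from~$\ell$, is congruent to~$1$ modulo~$N$, and has non-zero valuation at every place above~$\ell$. Through its action on the Tate module of~$A_k$, it defines an element of $\SL_2(F_{\ell}) = \SL_2(\Q_{\ell})^d$ which is hyperbolic in every factor. This element fixes~$x_{\infty}$ and acts on the completed local ring by changing the marking. That action preserves the curve~$t=1$ and commutes with the~$\alpha_i$. So the diagonal element $(\alpha,\ldots,\alpha)$ merely reparametrizes our lifted curve, and it fixes~$\xi$. Conjugating small unipotent elements by its powers, we obtain two opposite unipotent subgroups in each of the~$rd$ factors. Hence all of~$\SL_2(F_{\ell})^r$ fixes~$\xi$. It follows that~$\YY$ is stable under the $\ell$-adic Hecke correspondences of each copy of~$\XX$ separately.

Let $\mathcal{Z} \subset \XX$ be the closure of the $\ell$-adic Hecke orbit of~$x$, so that $\mathcal{Z}^r \subset \YY$. It lies in the non-ordinary locus, and is therefore proper. The strata of~$\XX$ on which a given set of partial Hasse invariants vanishes, and the others do not, are quasi-affine~\cite{GO}. A minimal stratum meeting~$\mathcal{Z}$ thus meets it in a finite Hecke-stable set. Let~$x'$ be a point of this set, and let~$\mathcal{B}$ be its algebra of $F$-linear quasi-endomorphisms. If~$\mathcal{B}$ were a field, its elements of norm one would have infinitely many orbits on $\SL_2(F_{\ell})/\SL_2(\OL_{\ell})$, and the Hecke orbit of~$x'$ would be infinite. So~$x'$ is supersingular, and~$\mathcal{B}$ is the quaternion algebra over~$F$ ramified at the places above~$p$ and~$\infty$.

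The completed local ring of~$\XX$ at~$x'$ is a product of Lubin--Tate deformation rings~$k\ps{u_w}$, completed over~$k$, where~$w$ runs over the places of~$F$ above~$p$. The variable~$u_w$ cuts out the zero locus of the corresponding Hasse invariant. The norm one group~$\mathcal{B}_w^1$ acts on the variable~$u_w$ alone, through an infinite group. By strong approximation, the elements of~$\mathcal{B}^1$ which are integral away from~$\ell$ and congruent to~$1$ modulo~$N$ are dense in $\prod_w \mathcal{B}_w^1$. These elements act as Hecke operators. So the ideal~$I$ of~$\YY$ in the completed local ring at $(x',\ldots,x')$ is stable under~$rd$ infinite groups, each acting on one of the~$rd$ variables.

Since~$\YY$ is irreducible and generically ordinary, it has a $k\ps{X}$-point centred at $(x',\ldots,x')$ whose~$rd$ coordinates are all non-zero. Moving this point, we see that every element of~$I$ vanishes on a product of~$rd$ infinite subsets of~$Xk\ps{X}$. By Weierstrass preparation, applied one variable at a time, $I=0$. Hence $\YY = \XX^r$.
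\end{proof}

\end{document}
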